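\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\mult}{mult}
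\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dev}{Dev}

\title{Uniform Thresholds in the Nagata--Biran--Szemberg Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an ample divisor on a smooth complex projective surface. We prove that the Seshadri constant of $H$ at $r$ very general points is maximal for every $r\geq\max\{9,H^2\}$, unless the surface is covered by curves of degree one. No curve in $|H|$ is needed. For $r\geq 9$ this proves the Nagata--Biran--Szemberg conjecture, with its predicted threshold, for every polarized surface that is not a scroll. For scrolls we prove it when $r\geq9$ and the Jacobian of the base has bad reduction at some place. In large degree we go far below the predicted threshold: $3600+43\log_2\log_2(9H^2)$ points suffice on every surface, unless it is fibered by curves of degree less than $9\sqrt{H^2/r}$.
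\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nagata's work on Hilbert's fourteenth problem led him to predict that a plane curve of degree $d$ has total multiplicity less than $d\sqrt r$ at $r\geq10$ very general points \cite{Nag59}. The question makes sense on any surface. Let $X$ be a smooth connected projective surface over $\CC$, let $H$ be an ample divisor on $X$, and put $h=H^2$.

\begin{definition}
Let $E_1,\ldots,E_r$ be the exceptional curves of the blow-up of $X$ at $r$ very general points. The \emph{$r$-point Seshadri constant} of $H$ is
\[
\varepsilon(H;r)=\sup\{\lambda\geq0 \mid H-\lambda(E_1+\cdots+E_r)\text{ is nef}\}.
\]
\end{definition}

A nef class has nonnegative square, so $\varepsilon(H;r)\leq\sqrt{h/r}$. We call $\varepsilon(H;r)$ \emph{maximal} when equality holds. This property does not change when $H$ is replaced by a multiple. Biran's stability theorem for symplectic packings \cite{Bir99} suggested the following statement \cite[Conj.~2.1]{SS04}.

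\begin{conjecture}[Nagata--Biran--Szemberg]\label{con:NBS}
If $|\nu H|$ contains a smooth connected curve of positive genus, then $\varepsilon(H;r)$ is maximal for every $r\geq\nu^2h$.
\end{conjecture}

OpenAI recently proved Nagata's conjecture \cite{OAI-P2}, and showed that $\varepsilon(H;r)$ is maximal for all sufficiently large $r$ \cite{OAI-NB}. Bruce obtained the threshold $\nu^2h$ when $|\nu H|$ contains a suitable nodal curve, and the threshold $4k^2h$ when $kH$ is very ample and is not the class of a line in $\PP^2$ \cite{Bru26}. Ito extended both results to every characteristic, and showed that in characteristic zero $kH$ need only be basepoint free \cite{Ito26}; see also \cite{LU26}. Sharper results are known for very general members of particular families, such as surfaces in $\PP^3$ \cite{Rol26,Cao26}.

The general results all begin with a curve on $X$ that is nodal or can acquire a node. The curve in Conjecture~\ref{con:NBS} may not move at all, and the integer $k$ above is not bounded in terms of $h$. We remove the need for such a curve.

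\subsection{Main Results}

Let $\phi=\phi(X,H)\geq1$ be the least degree $H\cdot C$ of a curve $C$ through a very general point of $X$.

\begin{theoremalpha}\label{thm:A}
Suppose that $\phi\geq2$. If $h\geq6$, then $\varepsilon(H;r)$ is maximal for every $r\geq h$. If $h\leq5$, then it is maximal for every $r\geq9$.
\end{theoremalpha}

The linear series $|H|$ may be empty. For example, the theorem gives the threshold $K_X^2$ whenever $H=K_X$ is ample and $K_X^2\geq6$, even if $p_g=0$. The hypothesis on $\phi$ cannot be dropped: for $H=\cO(1,n)$ on $\PP^1\times\PP^1$, a member of $|H|$ passes through $h+1$ general points, so $\varepsilon(H;h+1)$ is not maximal. The pair $(\PP^2,\cO(2))$ shows that $9$ cannot be replaced by $8$.

We call $(X,H)$ a \emph{scroll} if $X$ is a $\PP^1$-bundle over a curve and $H$ has degree one on the fibers.

\begin{corollaryalpha}\label{cor:B}
Suppose that $(X,\nu H)$ is not a scroll. Then Conjecture~\ref{con:NBS} holds for all $r\geq9$, and it holds without restriction on $r$ if $\nu^2h\geq6$.
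\end{corollaryalpha}

In large degree much more is true. Since $\varepsilon(H;r)\leq\phi$, maximality forces $r\geq h/\phi^2$. Up to a constant factor and a doubly logarithmic term, this necessary condition is sufficient.

\begin{theoremalpha}\label{thm:C}
For every polarized surface $(X,H)$, the constant $\varepsilon(H;r)$ is maximal as soon as
\[
r\geq\frac{81h}{\phi^2}\qquad\text{and}\qquad r\geq3600+43\log_2\log_2(9h).
\]
\end{theoremalpha}

By the Hodge index theorem, $\phi^2\geq h$ unless $\phi$ is the degree of a fiber of a morphism from $X$ onto a curve. So the first inequality matters only for fibered surfaces. On a surface without fibrations and with $h\leq10^{100}$, for instance, $4000$ points suffice, whatever the Picard number. We have not tried to optimize the constants.

Our last result applies to scrolls. We say that a smooth projective curve $B$ has a \emph{toric place} if its Jacobian has bad reduction over the completion of $\CC$ with respect to some non-archimedean absolute value. Equivalently, the dual graph of a semistable model over this completion contains a cycle. A very general curve of positive genus has a toric place. An elliptic curve has one exactly when its $j$-invariant is not an algebraic integer.

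\begin{theoremalpha}\label{thm:D}
Suppose that $\nu^2h\geq3$ and that $|\nu H|$ contains a smooth connected curve with a toric place. Then $\varepsilon(H;r)$ is maximal for every $r\geq\nu^2h$.
\end{theoremalpha}

We do not prove Conjecture~\ref{con:NBS} in full. Write $b=\nu^2h$. The case $r=b$ is known \cite[\S6]{Bru26}, and Theorem~\ref{thm:A} can be applied to multiples of $H$. The cases left open therefore lie among the following:
\begin{enumerate}
\item $b\leq5$ and $b<r\leq8$;
\item $(X,\nu H)$ is a scroll over a curve with no toric place, and $b<r<4b$.
\end{enumerate}

\subsection{Approach of the Proof}

We replace the nodal curve by a weighted cluster of infinitely near points. Suppose the weights $x_q$ satisfy $\sum x_q^2=h$ and the class $H-\sum x_qE_q$ is nef. Then the cluster bounds the vanishing of sections of $dH$, just as a singular member of $|H|$ through it would. The proof has three steps.

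\subsubsection{Interpolation on Cones}
Section~\ref{sec:cones} proves the required multiplicity bound on the cone over a curve with a toric place. This is a form of the argument of \cite{OAI-P2,Bru26}.

\subsubsection{From Clusters to Cones}
The cluster with weights $(2,1,\ldots,1)$ along a cusp behaves like a cuspidal member of $|H|$. The cusp is only a germ, but it can still be smoothed to an elliptic curve. In Section~\ref{sec:collisions} we let the $r$ points collide along this smoothing, and show that the limit linear series lives on an elliptic cone. We treat nodal germs in a similar way.

\subsubsection{Finding Nef Clusters}
The number $\sqrt{h/r}$ is usually irrational, but our clusters have rational weights. A curve that violates nefness must therefore do so by a definite amount. In Section~\ref{sec:nef} we show that this is incompatible with moving a point of sufficiently small weight on the curve.

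For Theorem~\ref{thm:A} one cusp is enough. For Theorem~\ref{thm:C} the required weight is tiny, and a curve may simply miss that point. We therefore use many nodes, each carrying a tail of $n_i$ points of weight proportional to $1/n_i$. A pair of consecutive tails excludes curves whose multiplicities lie in a certain range. These ranges fit together even if $n_{i+1}$ is as large as $n_i^2/4$, which is the source of the double logarithm.

\subsection{Relation to Prior Work}

\subsubsection{Degenerations}
The passage from a cone to a sheared triangle of exponents, and the row count, are due to OpenAI \cite{OAI-P2}; see also \cite{Tev26}. The tropical bound on exponents is due to Bruce when the dual graph is a cycle. She suggested using harmonic functions for other graphs \cite[\S1.3]{Bru26}. Section~\ref{sec:cones} follows that suggestion and also allows arithmetic places. Bounds of the type of Corollary~\ref{cor:weighted} appear in \cite{Rol26} and \cite[Prop.~8.1]{Ito26}. Ro\'e compared multipoint constants with local positivity at one point \cite{Roe04}, and valuative forms of Nagata's conjecture were introduced in \cite{DHKRS17}.

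\subsubsection{Moving Curves}
Differentiating a family of singular curves is the method of Ein--Lazarsfeld \cite{EL93} and Xu \cite{Xu94}. Lemma~\ref{lem:xu} is a version of their inequality for clusters. K\"uchle used the method to treat blow-ups with all weights equal to one \cite{Kuc96}, and Lemma~\ref{lem:level} extends that idea. The role of fibrations in lower bounds for $\varepsilon(H;r)$ appears in \cite{SS10}. The new ingredients are the use of cuspidal and nodal clusters in place of curves, and the tails at many scales.

\subsection*{Conventions}
We work over $\CC$ unless another field is named. For an $\RR$-divisor $D$ on a smooth projective variety, $\cL(D)$ is the space consisting of $0$ and the rational functions $g$ with $\dv(g)+D\geq0$.

\section{Interpolation on Cones}\label{sec:cones}

\subsection{Multiplicities and Normal Cones}

Let $W\neq0$ be a finite-dimensional space of sections of a line bundle on a smooth irreducible surface. Let $\mu_r(W)$ be the largest integer $\mu$ such that, for any $r$ distinct points, some nonzero element of $W$ has multiplicity at least $\mu$ at all of them. Put $\mu_r(0)=0$.

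The existence of such an element is the vanishing of the maximal minors of a jet evaluation map. Hence $\mu_r(W)$ is computed at any general $r$-tuple. It does not change when we shrink the surface or extend the ground field.

The next two lemmas are standard; compare \cite[Lem.~6.1 and \S2]{Bru26}.

\begin{lemma}\label{lem:RR}
If $\mu_r(H^0(X,dH))\leq d\sqrt{h/r}$ for all $d\geq1$, then $\varepsilon(H;r)$ is maximal.
\end{lemma}

\begin{proof}
Put $E=\sum E_i$ and $L=H-\sqrt{h/r}\,E$, so that $L^2=0$. Suppose $L\cdot C<0$ for some curve $C$. For small $t>0$ the class $L-tC$ has positive square and meets $H$ positively, so it is big. Then $L$ is big, and so is $H-\lambda E$ for some rational $\lambda>\sqrt{h/r}$. This contradicts the hypothesis, since the points are very general.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $S$ be a smooth irreducible affine surface, and let $G\in\cO(S)$ have as its divisor a smooth irreducible curve $B^\circ$. Let $W\subset\cO(S)$ be finite-dimensional. Let $W^{\mathrm{in}}\subset\cO(B^\circ)[u]$ be spanned by the functions $(f/G^j)|_{B^\circ}\,u^j$, where $0\neq f\in W$ and $j=\ord_{B^\circ}f$. Then $\mu_r(W)\leq\mu_r(W^{\mathrm{in}})$.
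\end{lemma}

\begin{proof}
Choose a basis $f_k=G^{j_k}f_k'$ of $W$ adapted to the order of vanishing along $B^\circ$. The family $\{G=tu\}\subset S\times\AA^1_u\times\AA^1_t$ is smooth over $\AA^1_t$. Its fiber is $S$ for $t\neq0$ and $B^\circ\times\AA^1$ for $t=0$. The functions $u^{j_k}f_k'$ restrict to a basis of $W$ on the former and to a basis of $W^{\mathrm{in}}$ on the latter. Injectivity of jet evaluation is an open condition on the relative configuration space, which gives the claim.
\end{proof}

\subsection{Rows in a Triangle}

\begin{lemma}\label{lem:rows}
Let $a,b,c,\beta$ be real numbers with $b,\beta>0$ and $(\beta+b)^2\geq br$. Let $F\neq0$ be a polynomial in $u$ and $v^{\pm1}$ over any field, and suppose that each monomial $u^jv^k$ of $F$ satisfies
\[
(a-j)\beta\leq k+c\leq(a-j)(\beta+b).
\]
Then $\sum_{i=1}^r\mult_{(1,\xi_i)}F\leq a(\beta+b)$ for all distinct nonzero $\xi_1,\ldots,\xi_r$.
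\end{lemma}

\begin{proof}
Write $F=(u-1)^pF_1$ with $F_1(1,v)\neq0$. Suppose $v^k$ occurs in $F$, and put $y=k+c$. The coefficient of $v^k$ is divisible by $(u-1)^p$, so its extreme exponents differ by at least $p$. These exponents lie between $\max\{0,a-y/\beta\}$ and $a-y/(\beta+b)$. Hence
\[
p\beta(\beta+b)/b\leq y\leq(a-p)(\beta+b).
\]
The number of nonzero roots of $F_1(1,v)$, counted with multiplicity, is at most the length of this interval. That length is $a(\beta+b)-p(\beta+b)^2/b\leq a(\beta+b)-pr$. Each $\xi_i$ is a root of order at least $\mult_{(1,\xi_i)}F-p$, and the claim follows.
\end{proof}

\subsection{Slopes on a Skeleton}

Let $B$ be a smooth projective connected curve with a toric place, and let $D$ be an $\RR$-divisor on $B$ of degree $b\geq3$. We call $(B,D)$ \emph{admissible} if $D$ has integer coefficients, or if $B$ has genus one and $D$ is supported at a single point.

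Let $K$ be the completion of $\CC$ at a toric place, with valuation $\val$. It is algebraically closed. Let $\Gamma\subset B_K^{\mathrm{an}}$ be the skeleton of a semistable model, with retraction $\tau$. For a piecewise linear function $\varphi$ on $\Gamma$, let $\Delta\varphi$ be the divisor whose coefficient at a point is minus the sum of the outgoing slopes there. The slope formula \cite[Thm.~5.15]{BPR13} gives
\begin{equation}\label{eq:slope}
\Delta(\val g)=\tau_*\dv(g)
\end{equation}
for every nonzero rational function $g$ on $B_K$.

Call $x\in\Gamma$ \emph{ordinary} if it is a point of type 2 in the interior of an edge and $x\notin\tau(\supp D)$. Orient that edge. Let $\psi_x$ be the function, unique up to a constant, with
\[
\Delta\psi_x=b\,x-\tau_*D.
\]
Let $\beta(x)$ be the slope of $\psi_x$ just after $x$. Its slope just before $x$ is then $\beta(x)+b$.

\begin{lemma}\label{lem:dense}
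If $(B,D)$ is admissible, the numbers $\beta(x)$ are dense in $\RR/\ZZ$.
\end{lemma}

\begin{proof}
Contract the bridges of $\Gamma$ and push the divisors forward. This does not change the slopes of $\psi_x$ on the other edges. The resulting graph has first Betti number $\delta\geq1$. If $\delta=1$ it is a circle, which we regard as one edge with one vertex. We put the vertex at the image of $\supp D$ if $D$ is not integral. If $\delta\geq2$ we take the points of valence at least three as vertices, so there are at most $3\delta-3$ edges.

For an edge of length $\ell$, let $R$ be the effective resistance between its ends in the rest of the graph. Foster's identity says that the numbers $\ell/(\ell+R)$ add up to $\delta$; see \cite{BF06}. So some edge has $\ell/(\ell+R)>1/3$. Orient it.

Let $x$ and $x'$ be ordinary points of this edge, with $x'$ at distance $\lambda$ after $x$. The function $\psi_{x'}-\psi_x$ is the potential of a current of size $b$ between $x$ and $x'$. Its slope just after $x'$ is therefore $-b\lambda/(\ell+R)$. The slope of $\psi_x$ changes by an integer between $x$ and $x'$. Thus
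\[
\beta(x')\equiv\beta(x)-\frac{b\lambda}{\ell+R}\pmod\ZZ.
\]
Ordinary points are dense in the edge, and $b\ell/(\ell+R)>1$.
\end{proof}

\subsection{Cones and Weighted Planes}

For a real number $a\geq0$ put
\[
R_a(B,D)=\bigoplus_{0\leq j\leq a}\cL\big((a-j)D\big)\,u^j.
\]
This is a space of functions on $(B\setminus\supp D)\times\AA^1$.

\begin{proposition}\label{prop:cone}
If $(B,D)$ is admissible and $r\geq b=\deg D$, then $\mu_r(R_a(B,D))\leq a\sqrt{b/r}$.
\end{proposition}

\begin{proof}
We work over $K$. By Lemma~\ref{lem:dense} we can choose an ordinary point $x$ and an integer $n$ such that $\beta=\beta(x)+n$ is greater than $\sqrt{br}-b$ and as close to it as we like. In particular $\beta>0$.

A small interval around $x$ is the skeleton of an annulus disjoint from $\supp D$. Choose a coordinate $v$ on this annulus such that $\val v$ vanishes at $x$ and increases along the edge. Let $0\neq g\in\cL((a-j)D)$. By \eqref{eq:slope}, the function $\varphi=\val g-(a-j)\psi_x$ satisfies $\Delta\varphi\geq0$ away from $x$. It therefore attains its minimum at $x$. So the slope of $\val g$ is at least $(a-j)\beta(x)$ just after $x$, and at most $(a-j)(\beta(x)+b)$ just before $x$.

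Expand $g=\sum_kc_kv^k$. These two slopes are the smallest and the largest $k$ for which $\val c_k$ is minimal. Every such $k$ thus satisfies
\begin{equation}\label{eq:window}
(a-j)\beta(x)\leq k\leq(a-j)(\beta(x)+b).
\end{equation}

Put $u'=uv^n$, and choose units $\xi_1,\ldots,\xi_r$ of the valuation ring with distinct residues. Suppose $0\neq F\in R_a(B,D)\otimes K$ has multiplicity at least $\mu$ at the points $(u',v)=(1,\xi_i)$. Expand $F$ in $u'$ and $v$, and scale it so that the least valuation of a coefficient is zero. Its reduction $\overline F$ is a nonzero polynomial in $u'$ and $v^{\pm1}$ over the residue field. The Taylor coefficients of $F$ at $(1,\xi_i)$ reduce to those of $\overline F$, so $\overline F$ has multiplicity at least $\mu$ at each $(1,\overline\xi_i)$.

We have $u^jv^k=(u')^jv^{k-nj}$. By \eqref{eq:window}, Lemma~\ref{lem:rows} applies to $\overline F$ with $c=na$. It gives $r\mu\leq a(\beta+b)$. Now let $\beta+b$ tend to $\sqrt{br}$.
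\end{proof}

Fix once and for all a Weierstrass polynomial $G(z,y)=y^2-z^3-g_4z-g_6$ defining an elliptic curve $B_0$ with transcendental $j$-invariant. Let $O$ be its point at infinity. Then $(B_0,bO)$ is admissible for every real $b\geq3$.

\begin{corollary}\label{cor:weighted}
For real numbers $n\geq0$ and $s\geq1$, let $P(n,s)$ be the span of the monomials $z^iy^k$ with $i+sk\leq n$. If $r\geq\max\{4s,9/s\}$, then $\mu_r(P(n,s))\leq n/\sqrt{rs}$.
\end{corollary}

\begin{proof}
Give $z$ and $y$ the weights $1$ and $s$. Then $G$ has weighted degree $\gamma=\max\{2s,3\}$. On $B_0$, the monomial $z^iy^k$ has a pole of order $2i+3k\leq(\gamma/s)(i+sk)$ at $O$. If $G^jf'\in P(n,s)$, then $f'$ has weighted degree at most $n-j\gamma$. Hence
\[
P(n,s)^{\mathrm{in}}\subset R_{n/\gamma}(B_0,bO),\qquad b=\gamma^2/s=\max\{4s,9/s\}.
\]
Apply Lemma~\ref{lem:normal} and Proposition~\ref{prop:cone}.
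\end{proof}

\section{Collisions at Clusters}\label{sec:collisions}

\subsection{Three Kinds of Clusters}

A \emph{weighted cluster} $\cK$ is a finite set of points $q$ on or infinitely near $X$, closed under taking predecessors, together with weights $x_q>0$. Its points on $X$ are its \emph{centers}. An infinitely near point is \emph{free} if it lies on exactly one exceptional curve. Let $m_q(C)$ be the multiplicity at $q$ of the strict transform of a curve or germ $C$. Put
\[
V_{\cK}(C)=\sum_qx_q\,m_q(C),\qquad\cK^2=\sum_qx_q^2.
\]
We use three kinds of clusters with one center $p$. Below, $z$ and $y$ are analytic coordinates at $p$.

\subsubsection{Monomial Clusters}
For rational $s\in[1,2]$, let $v_s$ be the monomial valuation with $v_s(z)=1$ and $v_s(y)=s$. Blowing up the center of a monomial valuation with values $\alpha\leq\alpha'$ contributes a point of weight $\alpha$, and replaces the values by $\alpha$ and $\alpha'-\alpha$. Repeating this gives a cluster with $V_{\cK}=v_s$ and $\cK^2=s$. Its weights lie in $\ZZ+s\ZZ$, and it depends only on $p$ and the tangent direction of $\{y=0\}$.

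If $s=1+1/n$, then $p$ has weight $1$ and is followed by $n$ points of weight $1/n$. We call these $n$ points a \emph{tail}. The first of them is free, and all of them lie on strict transforms of the exceptional curve of $p$.

\subsubsection{Nodal Clusters}
For rational $s_1,s_2\in(1,2]$, let $\nu_1$ and $\nu_2$ be the monomial valuations taking the values $(1,s_1)$ and $(s_2,1)$ on $(z,y)$. Their clusters share only $p$. Adding them gives a cluster in which $p$ has weight $2$, with
\[
V_{\cK}=\nu_1+\nu_2,\qquad\cK^2=s_1+s_2+2.
\]

\subsubsection{Cuspidal Clusters}
Let $b\geq6$ be an integer. Take successive points $p_1=p,p_2,\ldots,p_{b-3}$, where $p_3$ is the intersection of the first two exceptional curves and the other infinitely near points are free. Give them the weights $2,1,\ldots,1$, so that $\cK^2=b$. Then $V_{\cK}$ is the order of vanishing along the last exceptional curve.

A general smooth germ transverse to that curve maps to an ordinary cusp on $X$. We choose the coordinates so that this cusp is $y^2=z^3$. Then
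\begin{equation}\label{eq:cusp}
V_{\cK}(z)=2,\qquad V_{\cK}(y)=3,\qquad V_{\cK}(y^2-z^3)=b.
\end{equation}

\subsection{The Collision Inequality}

An \emph{arc} at $p$ is a pair of series $z(t),y(t)\in t\CC[[t]]$. We say that $f\in\CC[[z,y,t]]$ has multiplicity at least $\mu$ along the arc if $f\in(z-z(t),y-y(t))^\mu$. We write $f_0$ for the restriction of $f$ to $t=0$.

\begin{proposition}\label{prop:collision}
Let $\cK$ be one of the clusters above, and put $b=\cK^2$. Assume that $r\geq b$ if $\cK$ is cuspidal, and that $r\geq\max\{4b,9/b\}$ otherwise. Then there are $r$ distinct arcs at $p$ with the following property. If $f\in\CC[[z,y,t]]$ has multiplicity at least $\mu$ along each arc and $f_0\neq0$, then
\[
V_{\cK}(f_0)\geq\mu\sqrt{br}.
\]
\end{proposition}

\begin{proof}
In each case we will give the following data:
\begin{itemize}
\item an affine threefold $\cY\to\AA^1_t$, smooth along its irreducible special fiber $\cY_0$;
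\item a substitution $\Phi\colon(z,y)=(t^{\theta_1}Z,t^{\theta_2}Y)$, with $Z,Y\in\cO(\cY)$ and positive integers $\theta_1,\theta_2$;
\item a number $\rho>0$, and a sequence of polynomials $g\in\CC[z,y,t]$ tending to zero in $\CC[[z,y,t]]$, with integer weights $w(g)\geq0$ tending to infinity.
\end{itemize}
They will have four properties.
\begin{enumerate}
\item[(a)] Every element of $\CC[[z,y]]$ is a series $\sum c_gg_0$ with $c_g\in\CC$.
\item[(b)] We have $\Phi^*g=t^{w(g)}\overline g$, where the $\overline g\in\cO(\cY)$ are linearly independent on $\cY_0$.
\item[(c)] The span $W_N$ of the $\overline g|_{\cY_0}$ with $w(g)\leq N$ satisfies $\mu_r(W_N)\leq N/(\rho\sqrt{br})$.
\item[(d)] Every series $\sum_{w(g)\geq N}c_gg_0$ has $V_{\cK}\geq N/\rho$.
\end{enumerate}

\emph{The data imply the proposition.} Choose $r$ very general points of $\cY_0$, so that they compute $\mu_r(W_N)$ for every $N$. By smoothness they extend to $\CC[[t]]$-sections of $\cY$. Our arcs are the images of these sections under $\Phi$. They are distinct because $Z$ is nonconstant on $\cY_0$ in each case.

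By (a) and induction on the power of $t$, we can write $f=\sum c_g(t)g$ with $c_g\in\CC[[t]]$. Let $N$ be the minimum of $w(g)+\ord_tc_g$. In the $t$-adic completion of $\cO(\cY)$ we have
\[
\Phi^*f=\sum c_g(t)\,t^{w(g)}\,\overline g.
\]
By (b), the function $t^{-N}\Phi^*f$ is regular and restricts to a nonzero element of $W_N$.

Let $I$ be the ideal of one of the sections. Then $\Phi^*f\in I^\mu$. The quotient by $I^\mu$ is a free $\CC[[t]]$-module, so $t^{-N}\Phi^*f\in I^\mu$ as well. Restricting to $\cY_0$ gives $\mu\leq\mu_r(W_N)$. On the other hand, $c_g(0)=0$ whenever $w(g)<N$. Properties (d) and (c) now give $V_{\cK}(f_0)\geq N/\rho\geq\mu\sqrt{br}$.

\emph{The monomial case.} Here $b=s$. Choose $\theta_1,\theta_2$ with $\theta_2/\theta_1=s$, and put $\rho=\theta_1$. Let $\cY$ be the affine space with coordinates $Z,Y,t$. Take $g=z^iy^k$ with $w(g)=\theta_1i+\theta_2k$. Then $W_N=P(N/\rho,s)$, so (c) is Corollary~\ref{cor:weighted}. The other properties are clear.

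\emph{The cuspidal case.} If $b=6$ then $V_{\cK}=2v_{3/2}$, and the monomial case applies. Assume $b\geq7$. Put $(\theta_1,\theta_2)=(2,3)$ and $\rho=1$, and let
\[
\cY=\{G(Z,Y)=t^{b-6}u\},\qquad G_t=y^2-z^3-g_4t^4z-g_6t^6.
\]
Then $\cY_0=(B_0\setminus O)\times\AA^1$ and $\Phi^*G_t=t^bu$. Take
\[
g=G_t^j\,z^iy^k\quad(i,j\geq0,\ k\in\{0,1\}),\qquad w(g)=bj+2i+3k.
\]
Substituting $y^2=(y^2-z^3)+z^3$ proves (a). The functions $Z^iY^k$ have distinct pole orders $2i+3k$ at $O$. This proves (b), and shows that $W_N=R_{N/b}(B_0,bO)$. Proposition~\ref{prop:cone} gives (c), and \eqref{eq:cusp} gives (d).

\emph{The nodal case.} Put $b_i=1+s_i>2$, so that $b=b_1+b_2$. Choose a positive integer $\omega$ such that the numbers $\theta_i=\omega/b_i$ are integers. Then $\omega>\theta_1+\theta_2$. Put $\rho=\omega/b$, and let
\[
\cY=\{ZY-1=t^{\omega-\theta_1-\theta_2}u\},\qquad G_t=zy-t^{\theta_1+\theta_2}.
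\]
Then $\cY_0=\CC^\times\times\AA^1$ and $\Phi^*G_t=t^\omega u$. Take the polynomials $G_t^jz^k$ for $k\geq0$ and $G_t^jy^k$ for $k\geq1$, with weights $\omega j+\theta_1k$ and $\omega j+\theta_2k$. At $t=0$ they are exactly the monomials in $z$ and $y$. Properties (a) and (b) follow.

Put $a=N/\omega$. For $g=G_t^jz^k$ we have
\[
\frac{\nu_1(g_0)}{b_1}=j+\frac{k}{b_1}=\frac{w(g)}{\omega},\qquad\frac{\nu_2(g_0)}{b_2}=j+\frac{s_2k}{b_2}\geq\frac{w(g)}{\omega},
\]
because $s_2/b_2>1/2>1/b_1$. The case $g=G_t^jy^k$ is symmetric. So a series as in (d) has $\nu_1+\nu_2\geq ab=N/\rho$.

Finally, $W_N$ is spanned by the monomials $u^jZ^k$ with $-(a-j)b_2\leq k\leq(a-j)b_1$. A nonzero coefficient of $u^j$ thus vanishes at $Z=1$ to order at most $(a-j)b$. Lemma~\ref{lem:normal}, applied to the curve $Z=1$, gives $\mu_r(W_N)\leq\mu_r(P(ab,b))$. Corollary~\ref{cor:weighted} now gives (c).
\end{proof}

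\begin{corollary}\label{cor:criterion}
Let $\cK_1,\ldots,\cK_N$ be clusters of the three kinds above, with distinct centers. Let $r=r_1+\cdots+r_N$, where each pair $(\cK_i,r_i)$ satisfies the hypothesis of Proposition~\ref{prop:collision}. Suppose there is a number $A>0$ such that
\[
A^2\cK_i^2=\frac{hr_i}{r}\ \text{ for all }i,\qquad A\sum_iV_{\cK_i}(C)\leq H\cdot C\ \text{ for all curves }C\subset X.
\]
Then $\varepsilon(H;r)$ is maximal.
\end{corollary}

\begin{proof}
Put $\mu=\mu_r(H^0(X,dH))$. The arcs of Proposition~\ref{prop:collision} give $r$ distinct $\CC((t))$-points of $X$. Some nonzero element of $H^0(X,dH)\otimes\CC((t))$ has multiplicity at least $\mu$ at all of them. Multiplying by a power of $t$ gives $f\in H^0(X,dH)\otimes\CC[[t]]$ with $f_0\neq0$ and with multiplicity at least $\mu$ along each arc. Then
\[
dh\geq A\sum_iV_{\cK_i}(f_0)\geq\mu\sum_i\sqrt{A^2\cK_i^2\,r_i}=\mu\sqrt{hr}.
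\]
Apply Lemma~\ref{lem:RR}.
\end{proof}

\section{Nef Clusters}\label{sec:nef}

\subsection{Moving Curves}

Let $\cK$ be a union of clusters from Section~\ref{sec:collisions} with distinct centers, with all weights multiplied by a common number so that $\cK^2=h$. Keep the weights fixed and let the centers and the free points vary. The resulting clusters are parametrized by a smooth irreducible variety $T$. We say that $\cK$ is \emph{of nef type} if some member of $T$ satisfies $V_{\cK}(C)\leq H\cdot C$ for every curve $C$.

Suppose that $\cK$ is not of nef type. Then every member of $T$ is violated by an integral curve. There are only countably many possible Hilbert polynomials and multiplicities. So there is a smooth irreducible variety $S$, with a smooth morphism $S\to T$, carrying a family of violating integral curves with constant multiplicities $m_q$. Every small motion of the cluster lifts to $S$. We call a general member $C$ of this family a \emph{violating curve}, and write
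\[
e=H\cdot C,\qquad V=\sum_qx_qm_q>e,\qquad\kappa=\frac Vh,\qquad\Dev=\sum_q(m_q-\kappa x_q)^2.
\]
Then $\sum m_q^2=\kappa^2h+\Dev$. The Hodge index theorem gives $C^2\leq e^2/h$, and hence
\begin{equation}\label{eq:hodge}
\sum_qm_q^2-C^2\geq\Dev+\frac{V^2-e^2}{h}>\Dev.
\end{equation}

We need one known inequality. If an integral curve moves in a family in which it has multiplicity $m\geq2$ at a point that sweeps out a dense subset of $X$, then $C^2\geq m^2-m+1$; see \cite[Lem.~1]{Xu95} and \cite[Thm.~A]{KSS09}.

\begin{lemma}\label{lem:onepoint}
Let $C$ be a violating curve, and let $p$ be a center of $\cK$. Then $e\geq m_p\min\{\phi,\sqrt{3h/4}\}$. If $h\geq4$ and $\phi\geq2$, then $e\geq2m_p$.
\end{lemma}

\begin{proof}
If $m_p=1$, then the curves in the family cover a dense subset of $X$, so $e\geq\phi$. If $m_p\geq2$, then $e^2\geq h(m_p^2-m_p+1)$. The right side is at least $3hm_p^2/4$, and it exceeds $(2m_p-1)^2$ when $h\geq4$.
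\end{proof}

Let $q$ be a free point of $\cK$, lying on the exceptional curve $\Lambda$. We call $q$ \emph{movable} if $m_q\geq1$ and every point $q'\in\cK$ that is infinitely near $q$ and has $m_{q'}\geq1$ lies on a strict transform of $\Lambda$. For example, the first point of a tail is movable whenever it lies on $C$.

\begin{lemma}\label{lem:xu}
If $q$ is movable, then $\sum_{q'\in\cK}m_{q'}^2-C^2\leq m_q$.
\end{lemma}

\begin{proof}
Blow up all points of $\cK$ except $q$ and the points infinitely near $q$. Keep these points fixed, and move $q$ along $\Lambda$. Choose local coordinates $z,y$ such that $\Lambda=\{z=0\}$ and the moving point is $(0,t)$. The strict transforms $C'_t$ form a family of divisors, with local equations $f_t$.

The derivative $\dot f_t=\partial f_t/\partial t$ represents a global section of $\cO_{C_t'}(C_t')$. If this section vanished for all $t$, the family would be constant and $C_t'$ would contain $\Lambda$. So it is nonzero for general $t$. Fix such a $t$.

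Let $u_1=m_q,u_2,\ldots,u_n$ be the positive multiplicities at $q$ and at the points of $\cK$ infinitely near it. Blow up these points, and let $E_1,\ldots,E_n$ be the total transforms of the exceptional curves. The points follow $\Lambda$. So the order $\ord_i$ along the $i$-th exceptional curve is the monomial valuation with $\ord_i(z)=i$ and $\ord_i(y-t)=1$, and $\ord_i(f_t)=u_1+\cdots+u_i$.

Put $F(z,y,t)=f_t(z,y+t)$. Every monomial $z^ay^c$ of $F$ satisfies $ia+c\geq u_1+\cdots+u_i$. Since
\[
\dot f_t(z,y+t)=\partial_tF-\partial_yF,
\]
we get $\ord_i(\dot f_t)\geq u_1+\cdots+u_i-1$ for all $i$. This says that the pullback of $\dot f_t$ vanishes on the divisor $\sum u_iE_i-E_1$. Intersecting this divisor with the strict transform of $C'_t$ gives $(C'_t)^2\geq\sum u_i^2-u_1$. Finally, $(C_t')^2$ is $C^2$ minus the sum of the squares of the multiplicities at the fixed points.
\end{proof}

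We will use the following identity twice:
\begin{equation}\label{eq:identity}
(u-\theta)^2+2\theta-u=(u-1-\theta)^2+(u-1).
\end{equation}

\begin{lemma}\label{lem:level}
Suppose that all weights of $\cK$ lie in $\frac1Q\ZZ$ for a positive integer $Q$. Then a violating curve has no movable point of weight $1/Q$.
\end{lemma}

\begin{proof}
Suppose $q$ is such a point, and put $u=m_q$ and $\theta=\kappa/Q$. Since $V-e\geq1/Q$, we have $(V^2-e^2)/h\geq2\theta-1/(Q^2h)$. Lemma~\ref{lem:xu} and \eqref{eq:hodge} give
\[
(u-\theta)^2+2\theta-\frac1{Q^2h}\leq u.
\]
The cluster has at least two points, so $Q^2h\geq2$. By \eqref{eq:identity} we must have $u=1$ and $\theta^2\leq1/(Q^2h)$. The latter means $V^2\leq h$, so $C^2\leq e^2/h<1$. But $C$ passes through both $q$ and its predecessor, so Lemma~\ref{lem:xu} gives $C^2\geq1$.
\end{proof}

\subsection{Clusters with One Center}

\begin{proposition}\label{prop:one}
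Suppose that $\phi\geq2$.
\begin{enumerate}
\item If $h\geq6$, the cuspidal cluster with $\cK^2=h$ is of nef type.
\item If $h=3,4,5$, put $(A,s)=(\frac32,\frac43),\,(2,1),\,(2,\frac54)$ respectively. Then the cluster of $v_s$, with its weights multiplied by $A$, is of nef type.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $C$ is a violating curve. We first show that $C$ passes through no point of the cluster other than the center $p$.

In case (1), suppose that the last point of the cluster on $C$ is $p_l$ with $l\geq2$. If $l\geq4$ then $p_l$ is movable, and otherwise $p_2$ is movable. Both have weight $1$, which contradicts Lemma~\ref{lem:level} with $Q=1$.

In case (2) we have $A^2s=h$. For $h=4$ the cluster is a single point. For $h=3$ and $h=5$ the weights are $(\frac32,\frac12,\frac12,\frac12)$ and $(2,\frac12,\frac12,\frac12,\frac12)$. By Lemma~\ref{lem:level} with $Q=2$, the curve misses the tail.

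Thus $V=\frac32m_p$ if $h=3$, and $V=2m_p$ if $h\geq4$. Lemma~\ref{lem:onepoint} gives $V\leq e$, a contradiction.
\end{proof}

\subsection{Tails at Many Scales}

Let $A$ and $n_1,\ldots,n_N$ be positive integers with $n_i\geq8$, and let $b_1,\ldots,b_N\in[\frac{17}4,5]$ be rational. Let $\cK_i$ be the nodal cluster with
\begin{equation}\label{eq:params}
s_1=1+\frac1{n_i},\qquad s_2=b_i-3-\frac1{n_i}.
\end{equation}
Both numbers lie in $(1,2)$, and $\cK_i^2=b_i$. Let $\cK$ be the union of the $\cK_i$, with all weights multiplied by $A$. The valuation $\nu_1$ of $\cK_i$ contributes a tail of $n_i$ points of weight $A/n_i$, which we call the $i$-th tail.

\begin{proposition}\label{prop:many}
Suppose that $A^2\sum b_i=h$ and that:
\begin{enumerate}
\item $Q=n_N/A$ is an integer, and all weights of $\cK$ lie in $\frac1Q\ZZ$;
\item $n_{i+1}\leq n_i^2/4$ for all $i<N$;
\item $\sum_i1/n_i\geq10$;
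\item $3A\leq\min\{\phi,\sqrt{3h/4}\}$.
\end{enumerate}
Then $\cK$ is of nef type.
\end{proposition}

\begin{proof}
Suppose $C$ is a violating curve. Put $M=\kappa A$ and $\theta_i=M/n_i$, so that $\kappa x_q=\theta_i$ on the $i$-th tail. Call the index $i$ \emph{active} if $C$ passes through the first point of the $i$-th tail and $\theta_i>1/2$.

Suppose $i$ is not active. Then either all multiplicities on the tail vanish, or $0$ is a nearest integer to $\theta_i$. In both cases the tail contributes at least
\begin{equation}\label{eq:inactive}
n_i\theta_i^2=M^2/n_i
\end{equation}
to $\Dev$.

\emph{Step 1: no index is active.} Suppose otherwise, and let $i$ be the largest active index. The last tail has weight $1/Q$, so $i<N$ by (1) and Lemma~\ref{lem:level}. Let $u\geq1$ be the multiplicity of $C$ at the first point of the $i$-th tail. Combine Lemma~\ref{lem:xu}, \eqref{eq:hodge}, and \eqref{eq:inactive} for the index $i+1$. This gives
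\[
(u-\theta_i)^2+\frac{M^2}{n_{i+1}}<u.
\]
By \eqref{eq:identity} we have $u\leq(u-\theta_i)^2+2\theta_i$. Hence $M^2/n_{i+1}<2M/n_i$, and (2) gives
\[
M<\frac{2n_{i+1}}{n_i}\leq\frac{n_i}2.
\]
This contradicts $\theta_i>1/2$.

\emph{Step 2: the curve passes through only one center.} Put $\Sigma=\sum_qm_q^2$. By Step~1, \eqref{eq:inactive} and (3), we have $\Dev\geq10M^2$. Thus
\begin{equation}\label{eq:S1}
\Sigma\geq\kappa^2(h+10A^2).
\end{equation}
Let $k\geq1$ be the number of centers on $C$. Since $b_i\leq5$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:S2}
\kappa^2h^2=V^2\leq5A^2k\,\Sigma.
\end{equation}

Among these $k$ clusters choose one that contributes least to $\Sigma$. Move its center off $C$, keeping the other clusters fixed. We obtain an integral curve $C'\neq C$ in the same family. It has the same multiplicities as $C$ on the fixed clusters, so Noether's formula gives $C^2=C\cdot C'\geq(1-1/k)\Sigma$. Since $C^2\leq e^2/h<\kappa^2h$, we get $(k-1)\Sigma<k\kappa^2h$. With \eqref{eq:S1} and \eqref{eq:S2} this yields
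\[
10A^2(k-1)<h\qquad\text{and}\qquad(k-1)h<5A^2k^2.
\]
Hence $2(k-1)^2<k^2$, so $k\leq3$. If $k$ is $2$ or $3$, the second inequality gives $h<23A^2$. This is impossible, because $h\geq4NA^2$ and (3) forces $N\geq80$. So $k=1$.

\emph{Step 3: conclusion.} Let $p$ be the only center on $C$. The two valuations at $p$ satisfy $\nu_j(C)\leq s_jm_p$, and $s_1+s_2\leq3$. Therefore $V\leq3Am_p$. By (4) and Lemma~\ref{lem:onepoint} we get $V\leq e$, a contradiction.
\end{proof}

\section{Proofs of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $h\geq6$, apply Corollary~\ref{cor:criterion} to the cuspidal cluster of Proposition~\ref{prop:one}, with $N=A=1$. This gives maximality for all $r\geq h$.

If $h=3,4,5$, use the monomial cluster of that proposition instead. The required bound is $r\geq\max\{4s,9/s\}$, and this number is $27/4$, $9$ and $36/5$ respectively.

If $h=1$ or $h=2$, apply the first case to $3H$ or to $2H$. These divisors have self-intersection $9$ and $8$. The hypothesis on $\phi$ is not needed here, since it holds automatically for $3H$ and $2H$.
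\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Replace $H$ by $\nu H$, and let $B\in|H|$ be a smooth connected curve. The case $h\leq2$ was just treated with no hypothesis on $\phi$. By Theorem~\ref{thm:A}, it remains to show that $(X,H)$ is a scroll if $h\geq3$ and $\phi=1$.

Let $F$ be a curve of degree one through a very general point. It moves, so $F^2\geq0$. The Hodge index theorem gives $F^2\leq1/h$, so $F^2=0$. Hence $F$ is a fiber of a fibration $X\to\Gamma$ over a smooth curve. Every fiber has degree one and is therefore integral. So the fibration is relatively minimal, and $B$ is a section of it.

If $F$ had positive genus, then $K_{X/\Gamma}$ would be nef. This is Arakelov's theorem \cite{Ara71} in genus at least two, and follows from Kodaira's canonical bundle formula in genus one. Adjunction would then give $h=B^2=-K_{X/\Gamma}\cdot B\leq0$. So $F$ is rational, and $(X,H)$ is a scroll.
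\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $\phi=1$ then $r\geq81h$, and we apply Theorem~\ref{thm:A} to $3H$. If $\phi\geq2$ and $r\geq h$, we apply it to $H$. So we may assume that $\eta=\sqrt{h/r}$ is greater than $1$.

\emph{Dividing the points.} Put $A=\lceil2\eta\rceil$ and $\lambda=\eta^2/A^2$. Then $2\eta\leq A<3\eta$ and $1/9<\lambda\leq1/4$. Put
\[
N=\lceil4\lambda r/19\rceil,\qquad l=\lceil\log_2\log_2(9h)\rceil.
\]
We have $N>r/43$, so the hypothesis on $r$ gives $N\geq l+82$. Write $r=r_1+\cdots+r_N$ with $|r_i-r/N|<1$, and put $b_i=\lambda r_i$. Since
\[
\frac92<\frac{19}4\cdot\frac{N-1}N<\frac{\lambda r}N\leq\frac{19}4,
\]
we have $b_i\in[\frac{17}4,5]$. Moreover $r_i\geq4b_i$ and $A^2b_i=hr_i/r$.

\emph{Choosing the tails.} Define
\[
n_i=8\ \ (i\leq N-l-1),\qquad n_{N-l-1+j}=4\cdot2^{2^j}\ \ (1\leq j\leq l),\qquad n_N=rA^2n_{N-1}.
\]
Form the clusters $\cK_i$ and $\cK$ as in \eqref{eq:params}. We check the four hypotheses of Proposition~\ref{prop:many}.
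\begin{enumerate}
\item The number $Q=n_N/A=rAn_{N-1}$ is an integer. Each weight of $\cK$ is an integer combination of $A$, $A/n_i$ and $Ab_i=hr_i/(rA)$. These lie in $\frac1Q\ZZ$, because $n_i$ divides $n_N$ and $rA$ divides $Q$.
\item The inequality is clear for $i<N-1$. We have $n_{N-1}\geq36h$ by the choice of $l$, and $rA^2<9h$. Hence $n_N\leq n_{N-1}^2/4$.
\item At least $80$ of the $n_i$ equal $8$.
\item We have $3A<9\eta$. The bound $r\geq81h/\phi^2$ says that $9\eta\leq\phi$. The bound $r\geq108$ says that $9\eta\leq\sqrt{3h/4}$.
\end{enumerate}
So $\cK$ is of nef type, and Corollary~\ref{cor:criterion} shows that $\varepsilon(H;r)$ is maximal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Replace $H$ by $\nu H$, and let $B\in|H|$ be the given curve. Choose a rational function $g$ with $\dv(g)=B-B'$, where $B\not\subset\supp B'$. Let $S\subset X\setminus\supp B'$ be an affine open set that meets $B$. Identify $H^0(X,dH)$ with $W=\cL(dB')\subset\cO(S)$.

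If $0\neq f\in W$ vanishes to order $j$ along $B$, then $f/g^j\in\cL((d-j)B')$, and in particular $j\leq d$. Hence $W^{\mathrm{in}}\subset R_d(B,B'|_B)$. The pair $(B,B'|_B)$ is admissible of degree $h\geq3$. For $r\geq h$, Lemma~\ref{lem:normal} and Proposition~\ref{prop:cone} give $\mu_r(W)\leq d\sqrt{h/r}$. Lemma~\ref{lem:RR} completes the proof.
\end{proof}

\begin{thebibliography}{DHKRS17}

\bibitem[Ara71]{Ara71} S.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 1269--1293.

\bibitem[BF06]{BF06} M.~Baker and X.~Faber, \emph{Metrized graphs, Laplacian operators, and electrical networks}, Contemp. Math. \textbf{415} (2006), 15--33.

\bibitem[BPR13]{BPR13} M.~Baker, S.~Payne, and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem[Bir99]{Bir99} P.~Biran, \emph{A stability property of symplectic packing}, Invent. Math. \textbf{136} (1999), 123--155.

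\bibitem[Bru26]{Bru26} J.~Bruce, \emph{A tropical viewpoint on the Nagata--Biran--Szemberg conjecture}, arXiv:2610.41931.

\bibitem[Cao26]{Cao26} X.-Z.~Cao, \emph{Maximal multipoint Seshadri constants on very general surfaces in projective three-space}, arXiv:2612.00688.

\bibitem[DHKRS17]{DHKRS17} M.~Dumnicki, B.~Harbourne, A.~K\"uronya, J.~Ro\'e, and T.~Szemberg, \emph{Very general monomial valuations of $\PP^2$ and a Nagata type conjecture}, Comm. Anal. Geom. \textbf{25} (2017), 125--161.

\bibitem[EL93]{EL93} L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

\bibitem[Ito26]{Ito26} A.~Ito, \emph{Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies}, arXiv:2612.12634.

\bibitem[KSS09]{KSS09} A.~L.~Knutsen, W.~Syzdek, and T.~Szemberg, \emph{Moving curves and Seshadri constants}, Math. Res. Lett. \textbf{16} (2009), 711--719.

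\bibitem[K\"uc96]{Kuc96} O.~K\"uchle, \emph{Ample line bundles on blown up surfaces}, Math. Ann. \textbf{304} (1996), 151--155.

\bibitem[LU26]{LU26} A.~Laface and L.~Ugaglia, \emph{Maximal multipoint Seshadri constants and non-polyhedral nef cones}, arXiv:2612.07738.

\bibitem[Nag59]{Nag59} M.~Nagata, \emph{On the 14-th problem of Hilbert}, Amer. J. Math. \textbf{81} (1959), 766--772.

\bibitem[Ope26a]{OAI-P2} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, 2026, github.com/openai/math.

\bibitem[Ope26b]{OAI-NB} OpenAI, \emph{Maximal Seshadri constants on arbitrary polarized surfaces}, preprint, 2026, github.com/openai/math.

\bibitem[Ro\'e04]{Roe04} J.~Ro\'e, \emph{A relation between one-point and multi-point Seshadri constants}, J. Algebra \textbf{274} (2004), 643--651.

\bibitem[Rol26]{Rol26} S.~Rollenske, \emph{Transforming local positivity: from minimal valuations to irrational Seshadri constants}, arXiv:2611.18289.

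\bibitem[SS04]{SS04} B.~Strycharz-Szemberg and T.~Szemberg, \emph{Remarks on the Nagata conjecture}, Serdica Math. J. \textbf{30} (2004), 405--430.

\bibitem[SS10]{SS10} W.~Syzdek and T.~Szemberg, \emph{Seshadri fibrations of algebraic surfaces}, Math. Nachr. \textbf{283} (2010), 902--908.

\bibitem[Tev26]{Tev26} J.~Tevelev, \emph{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\bibitem[Xu94]{Xu94} G.~Xu, \emph{Curves in $\PP^2$ and symplectic packings}, Math. Ann. \textbf{299} (1994), 609--613.

\bibitem[Xu95]{Xu95} G.~Xu, \emph{Ample line bundles on smooth surfaces}, J. Reine Angew. Math. \textbf{469} (1995), 199--209.

\end{thebibliography}

\end{document}
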